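\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\li}{li}

\title{Primality Certificates Verifiable in Nearly Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every prime $n$ has a primality certificate which can be found in expected polynomial time and checked deterministically in $O((\log n)^{2+\epsilon})$ bit operations, essentially the cost of one Fermat test. Pomerance showed in 1987 that certificates with this verification time exist, but no polynomial-time method of finding them was known. The certificates which could be found in polynomial time took cubic time to check. Our certificate combines a modulus of the kind used to construct Carmichael numbers with a pair of non-commuting endomorphisms of an elliptic curve.
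\end{abstract}

\section{Introduction}
Checking the congruence $a^n\equiv a\pmod n$ takes $(\log n)^{2+o(1)}$ bit operations. It does not prove that $n$ is prime, because Carmichael numbers satisfy it for every $a$. Alford, Granville, and Pomerance \cite{AGP} constructed infinitely many Carmichael numbers, and Larsen \cite{La} constructed them in every arithmetic progression which has no elementary obstruction. We now know that there are $x^{1-o(1)}$ of them up to $x$ (see \cite{Gr}), and that infinitely many also pass the Baillie--PSW test (see \cite{Sh}). These results sharpen the question from which the subject arose: can one be \emph{certain} that $n$ is prime for the price of a Fermat test? Our main theorem says that one can, given a hint which is computable in expected polynomial time.

Such a hint is called a \emph{primality certificate}. Pratt's certificates \cite{Pr} can be checked in time $(\log n)^{3+o(1)}$, but finding them requires factoring $n-1$. The elliptic curve certificates of Goldwasser and Kilian \cite{GK}, made practical by Atkin and Morain \cite{AM}, also take cubic time to check. Adleman and Huang \cite{AH} extended them so that they can be found in expected polynomial time for every prime. With no hint at all, primality can be decided in polynomial time \cite{AKS}, and very recently in nearly cubic time \cite{Cubic}.

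In the other direction, Pomerance \cite{Po} proved that every prime has a certificate which can be checked with $O(\log n)$ multiplications mod $n$. It consists of an elliptic curve with a point whose order is a power of $2$ of size about $\sqrt n$, and the known methods of finding such a curve take exponential time. Bernstein \cite{Be} surveys these trade-offs. To our knowledge, no certificate for general primes was known which could be both found in polynomial time and checked in time $(\log n)^{3-c}$ for a fixed $c>0$.

We now sketch our method. Carmichael numbers exist because a relation in a commutative group, such as $a^{n-1}=1$, can hold modulo many primes at once. Non-commutative relations can be more selective. By a theorem of Deuring, two non-commuting endomorphisms $\alpha$ and $\beta$ of an elliptic curve in characteristic $p$ generate a quaternion algebra whose only ramified finite prime is $p$. This algebra is determined by the degrees and traces of $\alpha$, $\beta$, and $\beta\alpha$. The same degrees and traces therefore cannot occur in two different characteristics. If the degrees are powers of $2$ of size $n^{O(1)}$, then $\alpha$ and $\beta$ can be written as chains of $O(\log n)$ isogenies of degree $2$. Each link of a chain can be checked with a bounded number of multiplications mod $n$.

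The difficulty lies in checking the traces. A chain defined mod $n$ gives an endomorphism mod each $p\mid n$, and its trace may depend on $p$. Schoof's method would determine the trace, but it sends torsion points along the chain for about $\log n/\log\log n$ different primes, which is too slow. We instead include in the certificate a lift of each chain modulo $n^e$. Its action on the invariant differential determines the trace modulo $p^e$. This gives the trace exactly if $p$ is larger than about $n^{C/e}$. For the smaller primes it gives just enough to see that the claimed algebra ramifies there. One large prime factor is then sufficient to rule out all the others.

It remains to certify that $n$ has a large prime factor, or at least a large prime power factor. For this we use a modulus $L$ composed of many primes $r$ for which $r-1$ has only small prime factors. The constructions of \cite{AGP} and \cite{La} start from a modulus of this kind, because the exponent of $(\Z/L\Z)^\times$ is very small. We certify that the divisors of $n$ occupy very few classes in a large quotient of this group, and it follows that $n$ has few divisors. The relevant congruences are those of Adleman, Pomerance, and Rumely \cite{APR}, with each exponentiation replaced by a root supplied in the certificate.

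\begin{theorem}\label{main}
For every $\epsilon>0$ there are a deterministic algorithm $V$ and a probabilistic algorithm $P$ with the following properties.
\begin{enumerate}
\item Given an integer $n\geq2$ and a string $c$, the algorithm $V$ accepts or rejects after $O((\log n)^{2+\epsilon})$ bit operations.
\item If $V$ accepts $(n,c)$ for some $c$, then $n$ is prime.
\item Given a prime $n$, the algorithm $P$ outputs a string $c$ such that $V$ accepts $(n,c)$, in expected time $(\log n)^{O(1)}$.
\end{enumerate}
\end{theorem}

In Section \ref{end} we construct $L$ and deduce the theorem from the following statement, whose proof occupies Sections \ref{AP}--\ref{curves}.

\begin{proposition}\label{workhorse}
There are an absolute constant $e_0$ and a deterministic algorithm with the following properties. The algorithm takes an integer $n>1$ prime to $6$, an integer $e\geq e_0$, and a string, and it uses $(e\log^2 n)^{1+o(1)}$ bit operations. If it accepts, then either $n$ is a prime power or $n$ has more than $e/e_0$ distinct prime factors. If $n$ is a sufficiently large prime, then an accepted string can be found in expected time $(e\log n)^{O(1)}$.
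\end{proposition}

Several ingredients have a history. Kohel \cite{Ko} obtained endomorphisms from cycles of supersingular isogenies. Reading a trace from the action of a $p$-adic lift on differentials is the idea behind Satoh's algorithm \cite{Sa}, and lifts are computed as fixed points in \cite{CH} and \cite{BBEL}. Our search for quaternions of given norm follows the plan of \cite{KLPT}, which Wesolowski \cite{We} made rigorous under the generalized Riemann hypothesis. Since we need norms of size $n^{O(1)}$ for every $n$, we give a separate argument, based on Iwaniec's use of the half-dimensional sieve \cite{Iw}.

We rely on two results from 2026, a zero-free half-plane for Dirichlet $L$-functions and a lower bound for smooth shifted primes. They are stated as Theorems \ref{QRH} and \ref{smooth}. They are needed only to show that certificates exist and can be found. That an accepted number is prime follows from classical facts. We have not tried to optimize the running time of $P$, and we do not claim that it is practical. Our certificates have about $(\log n)^{2+\epsilon}$ bits, so they are longer than Pomerance's.

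\section{Notation}
The integer being tested is $n$, and $b=\lceil\log_2 n\rceil$. We call a quantity \emph{polynomial} if it is $b^{O(1)}$. The letters $p$, $q$, $r$, and $\ell$ denote primes, and $\omega(n)$ is the number of distinct primes dividing $n$. We write $\Nm$ for the norm in a quadratic field, and $\nrd$ and $\trd$ for the reduced norm and trace in a quaternion algebra. For non-zero rationals $x$ and $y$, we write $(x,y)_\Q$ for the algebra generated by two anticommuting elements with squares $x$ and $y$.

Arithmetic operations and greatest common divisors on $s$-bit integers cost $s^{1+o(1)}$ bit operations. We freely use the facts that primality can be tested in polynomial time and that polynomials over finite fields can be factored in expected polynomial time.

Lemma \ref{sieve} will fix a large absolute integer $C$. The parameters depending on it are
$$N=4^{Cb},\qquad k=4Cb,\qquad M=2^k=N^2,\qquad e_0=32C.$$
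Since $n>2^{b/2}$ for $n\geq5$, we have
\begin{equation}\label{size}
n^{e_0}>16M^3.
\end{equation}
The parameter $\epsilon$ appears only in Section \ref{end}.

\section{Primes in Arithmetic Progressions}\label{AP}
This section supplies the solutions of a norm equation which we will need in Section \ref{quaternions}. Throughout it, $n$ is a sufficiently large prime.

\begin{quoted}[\cite{O1}]\label{QRH}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{quoted}

We use two standard consequences. By the explicit formula \cite[Chapters 19--20]{Da}, a non-principal character $\psi$ mod $h$ satisfies
\begin{equation}\label{charsum}
\sum_{p\leq x}\psi(p)\log p\ll x^{7/8}\log^2(hx).
\end{equation}
Also, for each $\eta>0$ there is a $c>0$ such that
\begin{equation}\label{BV}
\sum_{h\leq x^{1/2-\eta}}\max_{(a,h)=1}\Big|\pi(x;h,a)-\frac{\li x}{\phi(h)}\Big|\ll x^{1-c}.
\end{equation}
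This follows from the usual proof of the Bombieri--Vinogradov theorem \cite[Chapter 28]{Da}, with Theorem \ref{QRH} used for conductors up to $x^{1/20}$. Both estimates are also immediate from the generalized Riemann hypothesis, which has since been proved (see \cite{Li}).

\begin{lemma}\label{smallq}
There is a prime $q\equiv3\pmod4$ with $7\leq q\leq b^{20}$ and $\big(\frac{-q}{n}\big)=-1$.
\end{lemma}
\begin{proof}
Let $\chi_4$ be the non-principal character mod $4$ and let $x=b^{20}$. By \eqref{charsum},
$$\sum_{7\leq p\leq x}\big(1-\chi_4(p)\big)\Big(1-\Big(\frac{-p}{n}\Big)\Big)\log p=(1+o(1))x+O(x^{7/8}b^2),$$
which is positive.
\end{proof}

Fix such a $q$ and let $\chi=\big(\frac{\cdot}{q}\big)$. We call a prime $\ell$ \emph{split} if $\chi(\ell)=1$ and \emph{inert} if $\chi(\ell)=-1$, in accordance with its behavior in $\Q(\sqrt{-q})$. We have $\chi(-1)=-1$, and $\chi(n)=-1$ by quadratic reciprocity.

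\begin{lemma}\label{sieve}
If $C$ is a sufficiently large absolute constant, then there are $\gg N/(nqb^2)$ split primes $m\leq N/(2n)$ such that every prime factor of $N-nm$ is split.
\end{lemma}
\begin{proof}
Put $\delta=1/C$, so that $n\leq N^{\delta/2}$, and set
$$Z=\frac{N}{2n},\qquad D=N^{1/2-\delta/2},\qquad z=N^{1/2-\delta},\qquad w_0=(\log q)^{16}.$$
Let $W$ be the product of the odd inert primes up to $w_0$. Then $qW=N^{o(1)}$. Let $\mathcal A$ be the set of integers $a=N-nm$, where $m\leq Z$ is a prime with
$$16nm\equiv-9N\pmod q,\qquad (ma,2W)=1.$$
Since $N$ is a square and $\chi(-n)=1$, each such $m$ is split. Since $16a\equiv25N\pmod q$, we also have $\chi(a)=1$. Every $a\in\mathcal A$ is prime to $2nqW$.

We sift $\mathcal A$ by the set $\mathcal P$ of inert primes $\ell>w_0$ other than $n$. If $d$ is a square-free product of such primes, then the number of multiples of $d$ in $\mathcal A$ is $X/\phi(d)+R_d$, where
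$$X=\frac{\li Z}{q-1}\prod_{\ell\mid W}\Big(1-\frac1{\ell-1}\Big).$$
Here $m$ ranges over at most $W$ reduced classes mod $qWd$. As $qWD\leq Z^{1/2-\delta/5}$, the estimate \eqref{BV} gives $\sum_{d<D}|R_d|\ll Z^{1-c}$ for some $c>0$ depending on $\delta$.

By \eqref{charsum} and partial summation, $\sum_{w\leq\ell<w'}\chi(\ell)/\ell\ll1/\log w$ whenever $w\geq w_0$. It follows that for all $2\leq w<w'$,
$$\prod_{\substack{w\leq\ell<w'\\ \ell\in\mathcal P}}\Big(1-\frac1{\ell-1}\Big)^{-1}\leq\Big(\frac{\log w'}{\log w}\Big)^{1/2}\Big(1+O\Big(\frac1{\log w}\Big)\Big)$$
with an absolute implied constant. Under this condition the half-dimensional sieve \cite[Theorem 11.13 and Chapter 14]{FI} shows that the number of $a\in\mathcal A$ with no prime factor in $\mathcal P$ below $z$ is at least
$$(f(s)-o(1))\,X\prod_{\substack{\ell<z\\ \ell\in\mathcal P}}\Big(1-\frac1{\ell-1}\Big)-\sum_{d<D}|R_d|,\qquad s=\frac{\log D}{\log z},$$
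where $f(s)\gg\sqrt{s-1}$ for $1\leq s\leq2$. In our case $1+\delta\leq s\leq 2$. Put
$$U=\prod_{\substack{\ell<z\text{ inert}\\ \ell\nmid2n}}\Big(1-\frac1{\ell-1}\Big)\gg\frac1{\log N},\qquad Y=\frac{ZU}{q\log N}.$$
We have found $\gg\sqrt\delta\,Y$ elements of $\mathcal A$ with no inert prime factor below $z$.

Such an element has at most two inert prime factors, counted with multiplicity, and their number is even because $\chi(a)=1$. We must therefore discard the elements $a=g\ell_1\ell_2$ with $z\leq\ell_1\leq N^{1/2}$, where $g\leq N^{2\delta}$ is a product of split primes.

Fix $g$ and $\ell_1$. Then $m$ lies in one class mod $qg\ell_1$. Thus $m$ and $\ell_2$ are the values of two linear polynomials on an interval of length $Z/(qg\ell_1)\geq N^{1/4}$. Their leading coefficients are $qg\ell_1$ and $-nq$, and their determinant is $\pm qN$. Only four primes not dividing $g$ can divide these three numbers, namely $2$, $q$, $n$, and $\ell_1$. The upper bound sieve \cite[Theorem 2.3]{HR} shows that both polynomials are prime for
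$$\ll\Big(\frac{g}{\phi(g)}\Big)^2\frac{Z}{qg\ell_1\log^2N}$$
values of the variable. By Mertens' estimates,
$$\sum_{\ell_1}\frac1{\ell_1}\ll\delta,\qquad \sum_g\frac{g}{\phi(g)^2}\ll\prod_{p<z\text{ split}}\Big(1+\frac1p\Big)\ll U\log N.$$
So we discard $O(\delta Y)$ elements. The implied constants in this bound and in the lower bound $\gg\sqrt\delta\,Y$ are absolute once $n$ is large in terms of $\delta$. Fixing $\delta$ sufficiently small leaves $\gg Y\gg N/(nqb^2)$ elements.
\end{proof}

\section{Loops and Witnesses}\label{loops}
We now describe the strings accepted in Proposition \ref{workhorse}. In this section $n>1$ is any integer prime to $6$.

Let $R$ be a finite commutative ring in which $6$ is invertible. A pair $(A,B)\in R^2$ with $4A^3+27B^2\in R^\times$ defines an elliptic curve $Y^2=X^3+AX+B$ over $R$. Given a root $\rho\in R$ of the cubic, put
\begin{equation}\label{velu}
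\tau=3\rho^2+A,\qquad A'=A-5\tau,\qquad B'=B-7\rho\tau.
\end{equation}
In terms of $\rho$ and $\tau$ we have
\begin{equation}\label{coords}
A=\tau-3\rho^2,\qquad B=2\rho^3-\tau\rho,\qquad 4A^3+27B^2=\tau^2(4\tau-9\rho^2).
\end{equation}
The same formulas give $(A',B')$ in terms of
\begin{equation}\label{dual}
\rho'=-2\rho,\qquad\tau'=9\rho^2-4\tau.
\end{equation}
Since $4\tau'-9\rho'^2=-16\tau$, the pair $(A',B')$ again defines an elliptic curve. V\'elu's map \cite{Ve}
$$(X,Y)\mapsto\Big(X+\frac{\tau}{X-\rho},\ Y-\frac{\tau Y}{(X-\rho)^2}\Big)$$
is an isogeny of degree $2$ onto this curve, with kernel generated by $(\rho,0)$, and it pulls $dX/Y$ back to $dX/Y$. These facts hold over the regular ring $\Z[\rho,\tau,1/(6\tau\tau')]$ with $\rho$ and $\tau$ indeterminates, and hence over $R$.

A \emph{loop of length $h$} over $R$ consists of a pair $(A_0,B_0)$ as above, called the \emph{base}, elements $\rho_0,\ldots,\rho_{h-1}$, and a unit $u$, called the \emph{multiplier}. We require that $\rho_i$ be a root of $X^3+A_iX+B_i$, where $(A_{i+1},B_{i+1})$ is computed from $(A_i,B_i)$ and $\rho_i$ by \eqref{velu}, and that
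$$(A_h,B_h)=(u^4A_0,u^6B_0).$$
Composing the $h$ isogenies with $(X,Y)\mapsto(X/u^2,Y/u^3)$ gives an endomorphism of the base curve. It has degree $2^h$ and multiplies $dX/Y$ by $u$.

Suppose two loops have the same base, multipliers $u_1$ and $u_2$, and endomorphisms $\alpha$ and $\beta$. Their \emph{concatenation} uses the roots of the first loop, followed by $u_1^2$ times the roots of the second. Its multiplier is $u_1u_2$ and its endomorphism is $\beta\alpha$.

\begin{lemma}\label{rigid}
Suppose $R$ is local. Consider a loop over $R$ of length $h$ and multiplier $u$, and let $t\in\Z$ be the trace of its endomorphism over the residue field. Then $u^2-tu+2^h=0$ in $R$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the endomorphism over $R$. Then $\alpha^2-t\alpha+2^h$ vanishes over the residue field. A homomorphism of elliptic curves over a local ring is either zero or an isogeny \cite[Theorem 2.4.2]{KM}, so it vanishes over $R$. Now apply it to $dX/Y$.
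\end{proof}

A \emph{witness of precision $e$} for $n$ consists of a ring $R=(\Z/n^e\Z)[T]/(T^2+c)$, specified by a residue $c$ mod $n^e$, three loops over $R$ of lengths $k$, $k$, and $2k$, and three integers $t_1,t_2,t_3$ of absolute value at most $2M$. Write $u_1,u_2,u_3$ for the multipliers, put $M_1=M_2=M$ and $M_3=M^2$, and set
\begin{equation}\label{deltas}
\Delta_1=t_1^2-4M,\qquad\Delta_2=Mt_1^2+Mt_2^2+t_3^2-t_1t_2t_3-4M^2.
\end{equation}
The following conditions must hold.
\begin{enumerate}
\item[(W1)] Modulo $n$, the first two loops have the same base and the third is their concatenation.
\item[(W2)] We have $u_i^2-t_iu_i+M_i=0$ in $R$ for $i=1,2,3$.
\item[(W3)] We have $\Delta_1\Delta_2=n^vw$ with $0\leq v<e$ and $(w,n)=1$.
\end{enumerate}

It matters that (W1) is imposed only modulo $n$. Non-commuting endomorphisms cannot be lifted together to high precision, so our three loops will have different bases modulo $n^e$.

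To explain \eqref{deltas}, let $\alpha$ and $\beta$ be $2\times2$ matrices of determinant $M$, and let $t_1,t_2,t_3$ be the traces of $\alpha,\beta,\beta\alpha$. Put $I=2\alpha-t_1$ and $J=\alpha\beta-\beta\alpha$. The Cayley--Hamilton theorem and Fricke's identity for the trace of a commutator give
\begin{equation}\label{fricke}
I^2=\Delta_1,\qquad J^2=\Delta_2,\qquad IJ=-JI.
\end{equation}
These identities also hold for endomorphisms of degree $M$ of an elliptic curve over a field, as one sees from their action on a Tate module.

\begin{proposition}\label{sound}
If $n$ has a witness of precision $e$ and $\omega(n)\leq e/e_0$, then $n$ is a prime power.
\end{proposition}
\begin{proof}
By (W3), the integers $\Delta_1$ and $\Delta_2$ are non-zero. Let $\mathcal H=(\Delta_1,\Delta_2)_\Q$. We first show that $\mathcal H$ ramifies at every prime dividing $n$.

Suppose $p^a$ exactly divides $n$. Choose a local factor $R_p$ of $R$ with residue characteristic $p$. It is a non-zero free module over $\Z/p^{ae}\Z$. By (W1), over its residue field the three loops define endomorphisms $\alpha$, $\beta$, and $\beta\alpha$ of a single curve $E$. Let $t_1',t_2',t_3'$ be their traces, and define $\Delta_1'$ and $\Delta_2'$ from them by \eqref{deltas}. Comparing Lemma \ref{rigid} with (W2) gives $(t_i-t_i')u_i=0$ in $R_p$. Hence
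\begin{equation}\label{cong}
t_i'\equiv t_i\pmod{p^{ae}}\qquad(i=1,2,3).
\end{equation}
By (W3), the $p$-adic valuations of $\Delta_1$ and $\Delta_2$ are at most $av<ae$. So $\Delta_1'/\Delta_1$ and $\Delta_2'/\Delta_2$ lie in $1+p\Z_p$, and in particular they are non-zero squares in $\Q_p$.

Since $\Delta_2'\neq0$, the identities \eqref{fricke} show that $\alpha$ and $\beta$ do not commute and that $\End(E)\otimes\Q=(\Delta_1',\Delta_2')_\Q$. By Deuring's theorem \cite[Section 42.1]{Vo}, this algebra ramifies exactly at $p$ and $\infty$. It becomes isomorphic to $\mathcal H$ over $\Q_p$, so $\mathcal H$ ramifies at $p$.

Now choose $p$ so that $p^a$ is as large as possible. Then
$$p^{ae}\geq n^{e/\omega(n)}\geq n^{e_0}>4M$$
by \eqref{size}. As $|t_i'|\leq2\sqrt{M_i}\leq2M$, the congruences \eqref{cong} are equalities for this $p$. Therefore $\mathcal H$ is equal to $(\Delta_1',\Delta_2')_\Q$, and it ramifies at no finite prime other than $p$. We conclude that $p$ is the only prime dividing $n$.
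\end{proof}

A witness can be checked with $O(b)$ operations in $R$, together with a bounded number of greatest common divisors and operations on integers of $O(eb)$ bits. (An element of $R$ is a unit exactly when its norm is prime to $n$.) The cost is $(eb^2)^{1+o(1)}$. To finish the proof of Proposition \ref{workhorse}, we must construct a witness when $n$ is prime.

\section{Constructing Quaternions with Specified Norm}\label{quaternions}
In this section and the next, $n$ is a large prime and $q$ is as in Lemma \ref{smallq}. We find $q$ by direct search. Let $F=\Q(\sqrt{-q})$. Its class number $h_F$ is at most $q$, and it is odd by genus theory. By listing reduced binary quadratic forms, we obtain in polynomial time a set $\mathcal I$ of integral ideals of norm at most $\sqrt q$, one in each ideal class. Since $n$ is inert, $\OO_F/n\OO_F=\F_{n^2}$.

Let $\mathcal H=F\oplus Fj$, where $j^2=-n$ and $j\xi=\bar\xi j$ for $\xi\in F$. Its reduced norm is
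$$\nrd(\xi+\eta j)=\Nm\xi+n\Nm\eta,$$
so it is a division algebra. For $\fd\in\mathcal I$, define the order
$$\OO_\fd=\OO_F\oplus\fd\bar\fd^{-1}j.$$
The map sending $\xi+\eta j$ to $\xi$ mod $n$ is a ring homomorphism $\OO_\fd\to\F_{n^2}$. We call $\theta=\xi+\eta j\in\OO_\fd$ \emph{unramified} if its image is not in $\F_n$. In that case
\begin{equation}\label{unram}
(\trd\theta)^2-4\nrd\theta\equiv(\xi-\bar\xi)^2\not\equiv0\pmod n.
\end{equation}

\begin{proposition}\label{quat}
In expected polynomial time, one can find $\fd\in\mathcal I$ and non-commuting elements $\alpha,\beta\in\OO_\fd$ of reduced norm $M$ such that $\alpha$, $\beta$, and $\beta\alpha$ are unramified.
\end{proposition}
\begin{proof}
For $\fa\in\mathcal I$ and $\xi\in\fa$, put $f_\fa(\xi)=\Nm\xi/\Nm\fa$. Call $(\fa,\xi)$ \emph{successful} if $f_\fa(\xi)=N-nm$ for a split prime $m$. For each $m$ counted by Lemma \ref{sieve}, there is an integral ideal $\mathfrak b$ of norm $N-nm$. Choosing $\fa$ so that $\fa\mathfrak b$ is a principal ideal $(\xi)$ gives a successful pair. Thus there are $\gg N/(nqb^2)$ successful pairs.

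In a reduced basis of $\fa$ we have $f_\fa(X,Y)\geq(X^2+Y^2)/2$. The coordinates of a successful $\xi$ therefore lie in $[-H,H)$, where $H$ is the least multiple of $n$ exceeding $\sqrt{2N}$. Since $f_\fa$ is anisotropic mod $n$, the congruence $f_\fa(X,Y)\equiv N\pmod n$ has exactly $n+1$ solutions. We can sample these uniformly by choosing $X$, solving for $Y$, and rejecting as necessary.

A \emph{trial} consists of choosing $\fa$ uniformly from $\mathcal I$ and then choosing uniformly a solution of the congruence in $[-H,H)^2$. There are $h_F(n+1)(2H/n)^2\ll qN/n$ equally likely outcomes. So a trial is successful with probability $\gg(qb)^{-2}$, and success can be recognized in polynomial time.

After a success, compute a prime ideal $\mathfrak m$ of norm $m$. The class of $\fd\bar\fd^{-1}$ is the square of the class of $\fd$, and $h_F$ is odd. By reduction of forms we can therefore find $\fd\in\mathcal I$ and $\eta\in F$ with $\fa\fd\bar\fd^{-1}\mathfrak m=(\eta)$. This gives an element
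$$\gamma=\xi+\eta j\in\fa\oplus\fa\fd\bar\fd^{-1}j,\qquad\nrd\gamma=N\Nm\fa.$$

Let $s=6(k+1)$. Perform a polynomial number of trials, enough that with probability at least $2/3$ there are more than $h_F^2s$ successes. Call the class of $\xi$ in $\F_{n^2}^\times/\F_n^\times$ its \emph{direction}. Any given direction occurs in a trial with probability at most $2/(n+1)$. With probability $1-o(1)$, then, all the trials have different directions. We repeat the batch of trials until both events occur. By the pigeonhole principle, we obtain elements $\gamma_i=\xi_i+\eta_ij$ for $0\leq i\leq s$ with different directions and with the same $\fa$ and $\fd$.

Set
$$\theta_i=\frac{\bar\gamma_0\gamma_i}{\Nm\fa}=\frac{\bar\xi_0\xi_i+n\eta_0\bar\eta_i}{\Nm\fa}+\frac{\bar\xi_0\eta_i-\eta_0\bar\xi_i}{\Nm\fa}\,j.$$
These are $s+1$ distinct elements of $\OO_\fd$ of reduced norm $N^2=M$. The image of $\theta_i$ in $\F_{n^2}$ lies in $\F_n^\times\xi_i/\xi_0$. In particular $\alpha=\theta_1$ is unramified, so it is not rational.

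The elements of $\OO_\fd$ which commute with $\alpha$ are algebraic integers in the imaginary quadratic field $\Q(\alpha)$. That field has at most $k+1$ integral ideals of norm $2^k$ and at most six units. Hence some $\theta_i$ does not commute with $\alpha$, and necessarily $i\geq2$. Take $\beta=\bar\theta_i$. The images of $\beta$ and $\beta\alpha$ lie in $\F_n^\times\xi_0/\xi_i$ and $\F_n^\times\xi_1/\xi_i$, so both are unramified.
\end{proof}

\section{Constructing Loops from Quaternions}\label{curves}
We next realize $\alpha$ and $\beta$ as loops over $\F_{n^2}$, and then lift the loops. An \emph{efficient representation} of an isogeny over a finite field is a description from which its domain, codomain, degree, and value at any given point can be computed in polynomial time. Its length must be polynomial in the logarithms of the degree and of the size of the field. We need the following result of Herl\'edan Le Merdy and Wesolowski, which extends an algorithm of Robert \cite{Ro}.

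\begin{quoted}[{\cite[Section 4]{HW}}]\label{division}
Given an efficient representation of an isogeny $\varphi$ of elliptic curves and a positive integer $d$, one can decide in polynomial time whether $\varphi/d$ is an isogeny, and if so compute an efficient representation of it.
\end{quoted}

\begin{lemma}\label{realize}
Let $\fd$, $\alpha$, and $\beta$ be as in Proposition \ref{quat}. In expected polynomial time, one can find two loops of length $k$ over $\F_{n^2}$ with the same base curve $E$, whose endomorphisms are the images of $\alpha$ and $\beta$ under an embedding $\OO_\fd\to\End(E)$.
\end{lemma}
\begin{proof}
We begin with Br\"oker's construction \cite{Br}. Compute the Hilbert class polynomial of $F$, which takes time polynomial in $q$. Since $n$ is inert in $F$, its roots mod $n$ are $j$-invariants of supersingular curves whose endomorphism rings contain $\OO_F$. They lie in $\F_{n^2}$ and the degree $h_F$ is odd, so one of them lies in $\F_n$. Let $E_0/\F_n$ be a curve with this invariant. Its Frobenius endomorphism $\pi$ satisfies $\pi^2=-n$.

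By listing all endomorphisms of degree $(q+1)/4$, we find one, say $\sigma$, with $\sigma^2-\sigma+(q+1)/4=0$. Put $\iota=2\sigma-1$, so that $\iota^2=-q$, and let $\iota'=\pi\iota\pi^{-1}$ be its Galois conjugate. The endomorphism $\iota\iota'-\iota'\iota$ kills the invariant differential, so its degree is divisible by $n$. That degree is at most $4q^2<n$, so $\iota$ and $\iota'$ commute, and $\iota'=\pm\iota$. The sign is negative because $\Q(\sqrt{-q})\neq\Q(\sqrt{-n})$. Sending $\sqrt{-q}$ to $\iota$ and $j$ to $\pi$ thus identifies $\mathcal H$ with $\End(E_0)\otimes\Q$. The elements of $\OO_F\oplus\OO_Fj$ are integer combinations of $1,\sigma,\pi,\sigma\pi$, so we have efficient representations of them.

Compute the isogeny $\psi:E_0\to E$ with kernel $E_0[\bar\fd]$. Its degree is $\nu=\Nm\fd\leq\sqrt q$. By the Deuring correspondence \cite[Section 42.2]{Vo}, the ring $\psi^{-1}\End(E)\psi$ is the right order of the ideal $\End(E_0)\bar\fd$. This right order contains $\OO_\fd$, because $\bar\fd\OO_\fd=\bar\fd+j\bar\fd$. We obtain the embedding
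$$\OO_\fd\to\End(E),\qquad\theta\mapsto\psi\circ(\nu\theta)\circ\hat\psi/\nu^2,$$
in which $\nu\theta\in\OO_F\oplus\OO_Fj$. From now on we regard $\alpha$ and $\beta$ as endomorphisms of $E$.

The Frobenius of $E_0$ over $\F_{n^2}$ is the odd integer $-n$, which preserves every finite subgroup. So $E$ and all its quotients are defined over $\F_{n^2}$ and have the same Frobenius. Their points of order $2$, and all isogenies between them, are then defined over $\F_{n^2}$ as well.

Suppose we have found isogenies $\varphi_1,\ldots,\varphi_i$ of the form \eqref{velu} with $\alpha=\alpha_i\varphi_i\cdots\varphi_1$. Then
$$\alpha_i=\psi\circ(\nu\alpha)\circ\hat\psi\circ\hat\varphi_1\circ\cdots\circ\hat\varphi_i\,/\,(2^i\nu^2),$$
where $\nu\alpha$ is evaluated on $E_0$. A single application of Theorem \ref{division} lets us evaluate $\alpha_i$. If $i<k$, then $\alpha_i$ is separable of even degree, so it kills one of the three points of order $2$. This point determines $\varphi_{i+1}$. When $i=k$, the map $\alpha_k$ is an isomorphism $(X,Y)\mapsto(X/u^2,Y/u^3)$, and we recover $u$ by evaluating it at a point with $XY\neq0$. This gives the loop for $\alpha$, and we treat $\beta$ in the same way.
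\end{proof}

Let $\mathcal W=\Z_n[T]/(T^2+q)$, where $\Z_n$ is the ring of $n$-adic integers. This is a complete discrete valuation ring with uniformizer $n$ and residue field $\F_{n^2}$.

\begin{lemma}\label{lift}
A loop over $\F_{n^2}$ of length $h$ whose multiplier satisfies $u^2\neq2^h$ can be lifted to a loop over $\mathcal W/n^e\mathcal W$ in time $(ehb)^{O(1)}$.
\end{lemma}
\begin{proof}
The roots $\rho_i$ are simple. Any lift $(A,B)$ of the base to $\mathcal W$ therefore determines unique lifts of $\rho_0,\ldots,\rho_{h-1}$, and hence of $(A_h,B_h)$. These are power series over $\mathcal W$ in the displacement of $(A,B)$ from a fixed lift. We need a zero of
$$G(A,B,u)=(u^{-4}A_h-A,\ u^{-6}B_h-B),$$
and we are given a zero mod $n$. By Hensel's lemma, it suffices to show that the differential $dG$ is surjective mod $n$ at that point. The lift can then be computed one power of $n$ at a time.

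Consider the differential form
$$\Omega=\frac{2A\,dB-3B\,dA}{4A^3+27B^2}=\frac{\rho\,d\tau-2\tau\,d\rho}{\tau(4\tau-9\rho^2)},$$
where the second expression comes from \eqref{coords}. Under the substitution \eqref{dual}, the numerator of the second expression is multiplied by $8$ and its denominator by $16$. Each step \eqref{velu} thus multiplies $\Omega$ by $1/2$. The substitution $(A,B)\mapsto(u^{-4}A,u^{-6}B)$ multiplies $\Omega$ by $u^2$.

Regard $\Omega$ at the base point as a non-zero linear form on $\F_{n^2}^2$. With $u$ held fixed, we have shown that
$$\Omega\circ dG=(2^{-h}u^2-1)\,\Omega\neq0.$$
On the other hand, $\partial G/\partial u=-(4A,6B)/u$ spans the kernel of $\Omega$. The image of $dG$ contains this kernel and is not equal to it, so $dG$ is surjective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{workhorse}]
The algorithm accepts if its input is a witness of precision $e$. Section \ref{loops} established the running time and the consequence of acceptance.

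Let $n$ be a large prime. Take the two loops of Lemma \ref{realize} and their concatenation, and let $t_1,t_2,t_3$ be the reduced traces of $\alpha,\beta,\beta\alpha$. The multipliers satisfy $u_i^2-t_iu_i+M_i=0$ in $\F_{n^2}$. If $u_i^2=M_i$, then $t_i=2u_i$ and $t_i^2\equiv4M_i\pmod n$, contrary to \eqref{unram}. So Lemma \ref{lift} lifts each of the three loops to $R=\mathcal W/n^e\mathcal W$.

Condition (W1) holds by construction, and (W2) follows from Lemma \ref{rigid}. Since $\alpha$ and $\beta$ do not commute and $\mathcal H$ is a division algebra, \eqref{fricke} gives $0<|\Delta_1|\leq4M$ and $0<|\Delta_2|\leq4M^2$. By \eqref{size} we have $0<|\Delta_1\Delta_2|<n^e$. As $n$ is prime, this implies (W3).
\end{proof}

\section{Constructing Certificates from Witnesses}\label{end}
It remains to certify that $n$ has few prime factors. Fix a rational $\epsilon\in(0,1/4)$, suppose $n$ is large in terms of $\epsilon$, and put
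$$x=b^{1+3\epsilon},\qquad y=b^\epsilon.$$
The constants in exponents of the form $O(\epsilon)$ will be absolute.

\begin{quoted}[{\cite[Theorem 1.2]{O2}}]\label{smooth}
For fixed $\delta\in(0,1/4)$ and $x\to\infty$, there are at least $x^{1-o(1)}$ primes $r\in(2x,5x]$ such that $r-1$ has no prime factor greater than $x^\delta$.
\end{quoted}

Write $\operatorname{rad}(m)$ for the product of the distinct primes dividing $m$.

\begin{lemma}\label{modulus}
There is an integer $K\leq y$ for which more than $bK$ primes $r\in(2x,5x]$ satisfy $r-1=K\operatorname{rad}(r-1)$ and have no prime factor of $r-1$ greater than $y$.
\end{lemma}
\begin{proof}
Theorem \ref{smooth} gives $x^{1-o(1)}$ primes with the second property. If $(r-1)/\operatorname{rad}(r-1)>y$, then $r-1$ has a square-full divisor greater than $y$. Only $O(xy^{-1/2})$ integers up to $5x$ have such a divisor. Among the remaining primes, some value $K\leq y$ of the quotient occurs at least $x^{1-o(1)}/y=b^{1+2\epsilon-o(1)}>bK$ times.
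\end{proof}

Take the least such $K$, let $\mathcal R$ be the corresponding set of primes, and set $L=\prod_{r\in\mathcal R}r$. Then $L>n^K$. Both $K$ and $\mathcal R$ can be computed by trial division in time $b^{2+O(\epsilon)}$.

For a prime $\ell\leq y$, let $\mathcal R_\ell$ be the set of $r\in\mathcal R$ with $\ell\mid r-1$. Write $\zeta_m=\exp(2\pi i/m)$. For $r\in\mathcal R_\ell$, let $\chi_{r,\ell}$ be the character mod $r$ which sends the least primitive root to $\zeta_\ell$, and put
$$g_{r,\ell}=\sum_{a\bmod r}\chi_{r,\ell}(a)\zeta_r^a,\qquad\Gamma_{r,\ell}=g_{r,\ell}^{\,\ell}.$$
The Gauss sum $g_{r,\ell}$ divides $r$. In terms of Jacobi sums,
\begin{equation}\label{jacobi}
\Gamma_{r,\ell}=\chi_{r,\ell}(-1)\,r\prod_{i=1}^{\ell-2}J(\chi_{r,\ell},\chi_{r,\ell}^i)\in\Z[\zeta_\ell].
\end{equation}

Let $S_\ell=\Z[\zeta_\ell]/n\Z[\zeta_\ell]$. A \emph{root table} for $n$ gives, for each prime $\ell\leq y$, a subset $\mathcal B_\ell\subset\mathcal R_\ell$ with fewer than $\ell$ elements. It also gives, for each $r\in\mathcal R_\ell$, an identity
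\begin{equation}\label{table}
\Gamma_{r,\ell}\prod_{s\in\mathcal B_\ell}\Gamma_{s,\ell}^{\,c_s}=z^\ell\quad\text{in }S_\ell,
\end{equation}
where $z\in S_\ell$ and the exponents $0\leq c_s<\ell$ depend on $r$ and $\ell$.

\begin{proposition}\label{few}
If $n$ has a root table and has no prime factor up to $5x$, then $\omega(n)\leq y^3$. If $n$ is prime, then a root table can be found in expected polynomial time.
\end{proposition}
\begin{proof}
Let $p\mid n$, fix $\ell\leq y$, and let $f$ be the order of $p$ mod $\ell$. For $r\in\mathcal R_\ell$, raising the Gauss sum to the power $p^f$ term by term gives
$$g_{r,\ell}^{\,p^f}\equiv\chi_{r,\ell}(p)^{-f}g_{r,\ell}\pmod p.$$
Since $g_{r,\ell}$ is invertible mod $p$, it follows that
$$\Gamma_{r,\ell}^{(p^f-1)/\ell}\equiv\chi_{r,\ell}(p)^{-f}\pmod p.$$
Reduce \eqref{table} modulo a prime ideal above $p$. The residue field has $p^f$ elements, and $z$ is non-zero in it. Raising to the power $(p^f-1)/\ell$ therefore turns the right side into $1$. The $\ell$th roots of unity are distinct in this field and $\ell\nmid f$, so
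$$\chi_{r,\ell}(p)\prod_{s\in\mathcal B_\ell}\chi_{s,\ell}(p)^{c_s}=1.$$
By multiplicativity, the same relation holds with $p$ replaced by any positive divisor $d$ of $n$. The vector of all the values $\chi_{r,\ell}(d)$ is thus determined by its entries with $r\in\mathcal B_\ell$. It takes at most $\prod_{\ell\leq y}\ell^{\ell-1}\leq2^{y^3}$ values.

Suppose two divisors $d$ and $d'$ have the same vector. For each $r\in\mathcal R$, the residue $d/d'$ is an $\ell$th power mod $r$ for every $\ell\mid r-1$. It is then a $\operatorname{rad}(r-1)$th power, so its order divides $K$. Hence $d^K\equiv d'^K\pmod L$, and $d=d'$ because $L>n^K$. We conclude that $n$ has at most $2^{y^3}$ divisors, so $\omega(n)\leq y^3$.

If $n$ is prime, then $S_\ell$ is a product of fewer than $\ell$ finite fields. The $\F_\ell$-vector space $S_\ell^\times/(S_\ell^\times)^\ell$ thus has dimension less than $\ell$. We find the fields by factoring the $\ell$th cyclotomic polynomial mod $n$, and we compute the coordinates of each $\Gamma_{r,\ell}$ as power residue symbols. Choose $\mathcal B_\ell$ to index a basis of their span. Linear algebra gives the exponents in \eqref{table}, and extracting an $\ell$th root in each field gives $z$.
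\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Integers below a threshold depending on $\epsilon$ are tested by trial division. For larger $n$, put $e=\lceil e_0y^3\rceil$. A certificate consists of a root table and a witness of precision $e$. The algorithm $V$ checks both parts, rejecting any string which is too long or is not of this form. It also checks that $n$ is not a perfect power and has no prime factor up to $5x$.

If $V$ accepts, then $\omega(n)\leq y^3\leq e/e_0$ by Proposition \ref{few}. Proposition \ref{workhorse} shows that $n$ is a prime power, and so $n$ is prime. Conversely, if $n$ is prime, then the same two propositions produce a certificate in expected polynomial time.

We finally count the operations used by $V$. The trial divisions cost $xb^{1+o(1)}$. The perfect power test consists of at most $b$ integer root extractions, each costing $b^{1+o(1)}$. The witness costs $(eb^2)^{1+o(1)}$. The root table contains at most $5xy$ identities. Each $\Gamma_{r,\ell}$ can be computed from \eqref{jacobi}, using a table of indices mod $r$, in time $x^{1+o(1)}y^{O(1)}$. Each identity \eqref{table} can then be checked with $y^{O(1)}$ multiplications mod $n$. The total is $b^{2+O(\epsilon)}$, and replacing $\epsilon$ by a small multiple of itself completes the proof.
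\end{proof}

\end{document}
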